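\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{topic}[theorem]{}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\qJ}{\mathbf J}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\DHm}{DH}

\begin{document}
\title{On the index theory of singular symplectic quotients}
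\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We first show that the image of a smooth density under the moment map of a
torus is smooth up to the vertex of every chamber. It follows that, for every
compact connected group, Witten's oscillatory integral has a complete
asymptotic expansion at a singular level, the equivariant heat trace has no
logarithmic terms, and the equivariant Weyl law holds with the sharp remainder.
We then turn to the deformation quantization of compact singular symplectic
quotients. We construct traces on the reduced algebra of an arbitrary invariant
star product with quantum moment map and prove an algebraic index theorem for
them. This extends the theorem of Fedosov and Nest--Tsygan to the stratified
spaces of Sjamaar--Lerman, with no restriction on the singularities.
\end{abstract}

\tableofcontents

\section*{Introduction}
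\addcontentsline{toc}{section}{Introduction}

The theory of star products, founded by
{\sc Bayen--Flato--Fronsdal--Lichnerowicz--Sternheimer} \cite{BFFLS}, rests on
three results about a compact symplectic manifold. Star products exist, each of
them has a canonical trace, and the trace of an idempotent is a characteristic
number. The last statement is the algebraic index theorem of {\sc Fedosov}
\cite{Fed96} and {\sc Nest--Tsygan} \cite{NT}. Reduced phase spaces, however,
are often not manifolds but stratified spaces in the sense of
{\sc Sjamaar--Lerman} \cite{SL}. {\sc Pflaum} \cite{Pfl} asked whether such
spaces can be quantized, and constructed star products on symplectic orbispaces
and orbifolds. For orbifolds, traces and an index theorem were then obtained by
{\sc Fedosov--Schulze--Tarkhanov} \cite{FST} and {\sc Pflaum--Posthuma--Tang}
\cite{PPT}. For quotients with worse singularities,
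{\sc Bordemann--Herbig--Pflaum} \cite{BHP} and {\sc Herbig--Iyengar--Pflaum}
\cite{HIP} found star products under algebraic conditions on the moment map. To
our knowledge, neither a trace nor an index theorem has been available for
these. The difficulty is visible in a linear model. The trace of the regular
stratum has a density whose $k$-th coefficient is homogeneous of degree $-2k$.
It need not be integrable at the vertex, and a regularized integral need not
vanish on commutators.

In this article we solve both problems for the quotient $M_0=J^{-1}(0)/G$ of a
compact Hamiltonian manifold by a compact connected group $G$. Every invariant
star product with a quantum moment map has a reduced algebra $\cA_0$. To each
chamber $\fc$ of regular values adjacent to $0$ we attach a trace $\Tr_\fc$ on
$\cA_0$. If the action is locally free at some point of $J^{-1}(0)$, its leading
term is the Liouville integral over $M_0$. Our main result, Theorem
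\ref{ThmIndex}, states that every idempotent matrix $p$ over $\cA_0$ satisfies
\[
 \Tr_\fc(p)=\frac1{|W|}\int_{M_\epsilon}\varrho^*\ch(p)\;e^{\theta_\epsilon}\,
 \hat A(M_\epsilon)\prod_{\alpha>0}\big(e^{c_\alpha/2}-e^{-c_\alpha/2}\big).
\]
Here $M_\epsilon$ is the orbifold obtained by reducing at a small
$\epsilon\in\fc$, and $\varrho$ maps it to $M_0$. The class $\theta_\epsilon$
comes from the characteristic class of the star product, and the $c_\alpha$ are
Chern classes attached to the roots. If $0$ is a regular value, the right side
is that of the Fedosov--Nest--Tsygan formula.

The analytic input is elementary, but it also answers several questions on
singular equivariant asymptotics. For Witten's integral \cite{Wit} with an
arbitrary amplitude at a singular level, the leading term was studied by
{\sc Ramacher} \cite{RamW}, and a complete expansion was found by
{\sc Delarue--Ramacher} \cite{DR} for circle actions. We prove that one exists
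for all compact connected groups. The equivariant heat expansion of
{\sc Br\"uning--Heintze} \cite{BH84} allows powers of $\log t$, and the remainder
in the equivariant Weyl law of {\sc Ramacher} \cite{RamS} contains a power of a
logarithm. We show that in both cases the logarithms are absent.

Several ideas are taken from earlier work. The passage to a maximal torus
follows {\sc Guillemin--Lerman--Sternberg} \cite{GLS}, {\sc Jeffrey--Kirwan}
\cite{JK} and {\sc Martin} \cite{Mar}. The recursion in Lemma \ref{LemOrthant} is
familiar from the theory of splines \cite{BHR}. Shifting the level was used for
Riemann--Roch numbers by {\sc Meinrenken--Sjamaar} \cite{MS}, and
{\sc Delarue--Ioos--Ramacher} \cite{DIR} gave a Riemann--Roch formula for
singular circle quotients. Unlike \cite{DR,DIR}, we do not write our
coefficients as explicit integrals over the strata. Nor do we classify all
traces on $\cA_0$; in particular, the additional traces carried by the twisted
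sectors of an orbifold are not treated.

Section \ref{SecPre} fixes notation and lists the results we quote. Section
\ref{SecDens} contains the analysis of densities near a singular value and its
consequences. The traces are constructed in Section \ref{SecTrace}, and the index
theorem is proved in Section \ref{SecIndex}.

\section{Preliminaries}\label{SecPre}

\begin{topic}\label{TopHam}{\bf Hamiltonian spaces }
Let $G$ be a compact connected Lie group with maximal torus $T$ of dimension
$r$, Weyl group $W$ and root system $R\subset\ft^*$. A vector has {\it weight}
$\beta\in\ft^*$ if each $\xi\in\ft$ acts on it by $i\beta(\xi)$. We fix an
invariant inner product on $\fg$ and normalize Lebesgue measure on $\ft^*$ so
that the weight lattice has covolume one. The derivative on $\ft^*$ in the
direction $\beta$ is written $\partial_\beta$.

Unless stated otherwise, $(M,\omega)$ is a compact connected symplectic manifold
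of dimension $2n$ with a Hamiltonian $G$-action and equivariant moment map $J$.
The moment map of $T$ is $J_T$. We assume that $Z=J^{-1}(0)$ is not empty and put
$M_0=Z/G$. Cohomology has complex coefficients. We use the following facts.
\begin{itemize}
\item[(H1)] Near an orbit in $Z$ with stabilizer $H$, the manifold is
 $G\times_H(\fm^*\times V)$, with $\fm=\mathfrak h^\perp$ and $V$ a unitary
 representation of $H$. The moment map is $[g,y,v]\mapsto\Ad^*_g(y+J_V(v))$,
 where $J_V$ is quadratic. If one point of $Z$ has finite stabilizer, such points
 are dense in $Z$ \cite{SL}.
\item[(H2)] For small $\delta>0$, the set $Y=\{|J|\le\delta\}$ is a manifold with
 boundary and has $Z$ as an equivariant deformation retract \cite{Ler}. The
 restriction $H_G(M)\to H_G(Y)$ is surjective \cite{Kir}.
\end{itemize}
We write $\varrho:Y\to M_0$ for the retraction followed by the quotient map.
\end{topic}

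\begin{topic}{\bf Traces and indices }
Star products are bidifferential and satisfy
$[f,g]_\star=i\lambda\{f,g\}+O(\lambda^2)$. We put
$\cA=(C^\infty(M)[[\lambda]],\star)$. On any symplectic manifold, the compactly
supported elements of $\cA$ have a {\it canonical trace}
\[
 \Tr(a)=(2\pi\lambda)^{-n}\int_M a\,t\,\omega^n/n!,\qquad
 t\in1+\lambda C^\infty(M)[[\lambda]].
\]
Every local equivalence with the Moyal--Weyl product turns it into the same
expression with $t=1$, and this property characterizes it. In particular, it is
preserved by equivalences and is multiplicative for products of manifolds.

Let the manifold be compact, and let $e$ be an idempotent matrix over $\cA$ whose
leading term has image bundle $E$. The algebraic index theorem \cite{Fed96,NT}
says that
\begin{equation}\label{EqAIT}
 \Tr(e)=\int_M\ch(E)\,\hat A(M)\,e^{\theta},\qquad
 \theta\in\frac{[\omega]}{2\pi\lambda}+H^2(M)[[\lambda]],
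\end{equation}
where $\theta$ is the characteristic class of $\star$. We normalize $\theta$, and
choose the sign relating $\omega$ to the bracket, so that the formula has this
form.
\end{topic}

\begin{topic}{\bf Quantum reduction }
From now on $\star$ is $G$-invariant. A {\it quantum moment map} is an
equivariant linear map $\qJ:\fg\to\cA$ with $\qJ=J+O(\lambda)$ and
\begin{equation}\label{EqQMM}
 [\qJ(\xi),a]_\star=i\lambda\;\xi\cdot a\qquad(\xi\in\fg,\ a\in\cA).
\end{equation}
Fedosov's construction with an invariant connection always provides such a pair
$(\star,\qJ)$; we fix an arbitrary one. The {\it reduced algebra} is
\[
 \cA_0=\cA^G/\cI,\qquad \cI=\big(\cA\star\qJ(\fg)\big)^G .
\]
Restricting leading terms to $Z$ gives a {\it symbol map}
$\cA_0\to C^\infty(M_0)$. If the components of $J$ generate the vanishing ideal
of $Z$ and their Koszul complex is a resolution, this is the construction which
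yields a star product on $M_0$ in \cite{BHP}. We do not assume these conditions.
The next two results hold without compactness of $M$.
\begin{itemize}
\item[(Q1)] The pair $(\star,\qJ)$ has a class
 $\theta_G=[\omega_G]/2\pi\lambda+\theta'$ which lifts $\theta$. Here $\omega_G$
 is the equivariant extension of $\omega$ by $J$, and
 $\theta'\in H^2_G(M)[[\lambda]]$. Two pairs have the same class if and only if an
 invariant equivalence carries one to the other. For a Fedosov product, the class
 is represented by the Weyl curvature extended by $\qJ$ \cite{RW}.
\item[(Q2)] If $G=T$ acts freely on $Z$, then $\cA_0$ is a star product algebra on
 $M_0$, compatibly with restriction to invariant open sets \cite{Fed98,BHW}. Its
 characteristic class is the image of $\theta_T$ in $H^2(M_0)((\lambda))$
 \cite{Rei}.
\end{itemize}
The description in (Q1) shows that $\theta_G$ is compatible with products and
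with restriction to subgroups and invariant open sets. It also shows that, for a
torus, $\theta'$ does not change when the same constant is subtracted from $J$
and $\qJ$.
\end{topic}

\begin{topic}{\bf Duistermaat--Heckman distributions }
Let $T$ act on a symplectic manifold $M$ with proper moment map $J_T$. For a
regular value $\mu$, let $(P_\mu,\omega_\mu)$ be the orbifold $J_T^{-1}(\mu)/T$
and $\kappa:H_T(M)\to H(P_\mu)$ the Kirwan map. For
$\eta\in\prod_kH^{2k}_T(M)[[\lambda]]$, let $\DHm(M,\eta)$ be the suitably
normalized Fourier transform of the equivariant integral of
$\eta\exp(\omega_T/2\pi\lambda)$. It is a Laurent series in $\lambda$ of
distributions on $\ft^*$ supported in $J_T(M)$; the part of $\eta$ of degree $2k$
contributes with a factor $\lambda^{k-n}$. The following properties are standard
\cite{DH,GLS,JK,Par}.
\begin{itemize}
\item[(D1)] At regular values, $\DHm(M,\eta)$ has the density
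 $\lambda^{-r}\int_{P_\mu}\kappa(\eta)\exp(\omega_\mu/2\pi\lambda)$.
\item[(D2)] If $M$ is compact, then
 $\DHm(M\times M',\eta\eta')=\DHm(M,\eta)*\DHm(M',\eta')$.
\item[(D3)] Over a convex set of regular values the $P_\mu$ may be identified,
 and $[\omega_\mu]=\kappa[\omega_T]+2\pi\ell(\mu)$ with $\ell$ linear. For a weight
 $\beta$, the class $\ell(\beta)$ is, up to a universal sign, the Chern class of
 the associated line bundle.
\end{itemize}
For the group $G$, choose positive roots and put
$\varpi(\mu)=\prod_{\alpha>0}(\alpha,\mu)/(\alpha,\rho)$, where $\rho$ is their
half sum. For $f\in C^\infty(M)^G$ define $m_f$ on the open positive Weyl chamber
by
\begin{equation}\label{EqMf}
 \int_Mf\,\phi(J)\,e^{\omega/2\pi}=\int m_f\,\varpi\,\phi\;d\mu ,
\end{equation}
where $\phi$ runs through the invariant test functions supported in the regular
set of $\fg^*$. At regular values of $J$, $m_f(\mu)$ is the integral of
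$fe^{\omega/2\pi}$ over the reduced space at $\mu$. Harish-Chandra's formula for
coadjoint orbits gives, on the open positive Weyl chamber,
\begin{equation}\label{EqHC}
 m_f=\prod_{\alpha>0}(-\partial_\alpha)\;(J_T)_*\big(fe^{\omega/2\pi}\big).
\end{equation}
\end{topic}

\section{Densities near a singular value}\label{SecDens}

\begin{lemma}\label{LemOrthant}
Let $C=\R^j\times[0,\infty)^k$, and let $L:\R^{j+k}\to F$ be a surjective linear
map. Call a face of $C$, including $C$ itself, \emph{full} if $L$ maps its span
onto $F$. Choose finitely many linear hyperplanes in $F$ which cover the images
of all other faces. Then for every Schwartz function $f$ on $C$, the measure
$L_*(f\,dx)$ has a bounded density. On each component of the complement of the
hyperplanes, this density extends smoothly to the closure, and each of its
derivatives is bounded by a Schwartz seminorm of $f$.
\end{lemma}
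\begin{proof}
For a full face $K$, the density of $L_*(f|_K)$ is the integral of $f$ over the
fibers of $L|_K$. It is bounded by a Schwartz seminorm. Every vector of $F$ is of
the form $Lv$ with $v$ in the span of $K$, and integration by parts gives
\[
 \partial_{Lv}\,L_*(f|_K)=L_*(\partial_vf|_K)+\sum_{K'}c_{K'}\,L_*(f|_{K'}).
\]
Here $K'$ runs through the facets of $K$, and the $c_{K'}$ are constants. The
terms with $K'$ not full vanish outside the hyperplanes. By induction, every
derivative of $L_*(f\,dx)$ is, outside the hyperplanes, a finite sum of images of
derivatives of $f$ on full faces. Hence it is bounded there. On a convex open
set, a function whose distributional derivatives are all bounded is smooth with
Lipschitz derivatives, so it extends smoothly to the closure.
\end{proof}

\begin{topic}\label{TopModel}{\bf Model maps }
Let $\mathfrak a$ be a real vector space and $L:\R^{j+k}\to\mathfrak a^*$ a linear
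map with image $F$. We call
\[
 \Psi:\R^j\times\C^k\to\mathfrak a^*,\qquad
 \Psi(y,z)=L(y,|z_1|^2,\dots,|z_k|^2),
\]
a {\it model map}. Let $b$ be a Schwartz function on $\R^j\times\C^k$. Its mean
over the arguments of the $z_i$ is a Schwartz function of $y$ and the $|z_i|$,
even in each $|z_i|$. Since $s^{-1}\partial_s$ preserves even Schwartz functions,
the mean is a Schwartz function $f$ of $(y,|z_1|^2,\dots,|z_k|^2)\in C$, and it
depends continuously on $b$. Thus $\Psi_*b=\pi^kL_*f$, and Lemma
\ref{LemOrthant} applies to this measure on $F$.

By (H1) for the torus, $J_T$ is given by a model map near each orbit in
$J_T^{-1}(0)$, because the slice splits into complex lines. A density supported
in such a tube lifts to $T\times\fm^*\times V$. After integration over $T$, its
image under $J_T$ therefore has the form $\Psi_*b$.
\end{topic}

\begin{proposition}\label{PropChamber}
There are a ball $B\subset\ft^*$ around $0$ and finitely many linear hyperplanes,
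including the root hyperplanes, with the following property. For every component
$\fc$ of the complement of the hyperplanes, $B\cap\fc$ consists of regular values
of $J_T$. For every smooth density $\sigma$ on $M$, the measure $(J_T)_*\sigma$ is
smooth on $B\cap\fc$ and extends smoothly to the closure.
\end{proposition}
\begin{proof}
Cover $J_T^{-1}(0)$ by finitely many tubes, and choose $B$ so that they cover
$J_T^{-1}(\overline B)$. For a tube in which $L$ is not onto $\ft^*$, take a
hyperplane containing its image. For the other tubes take the hyperplanes of
Lemma \ref{LemOrthant}. These contain the critical values of the model map. A
partition of unity completes the proof.
\end{proof}

We call the components $\fc$ the {\it chambers}. A distribution on $\ft^*$ is
{\it admissible} if it is a finite sum of derivatives of measures
$(J_T)_*\sigma$. Admissible distributions are stable under differentiation and
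under multiplication by linear functions. Each of them has a limit
\[
 \ev_\fc(\nu)=\lim_{\mu\to0,\ \mu\in\fc}\nu(\mu).
\]
This is all that Sections \ref{SecTrace} and \ref{SecIndex} need. The rest of the
present section draws the analytic consequences.

\begin{lemma}\label{LemOsc}
For a model map $\Psi$ and a Schwartz function $b$ on
$\R^j\times\C^k\times\mathfrak a$, the integral
$\int e^{i\langle\Psi(y,z),X\rangle/h}\,b(y,z,X)$ has an asymptotic expansion in
nonnegative integer powers of $h$ as $h\to0^+$.
\end{lemma}
\begin{proof}
Let $g(\mu,X)$ be the density of $\Psi_*b(\cdot,X)$ on $F$, and put
$\hat g(\mu,\eta)=\int e^{i\langle\eta,X\rangle}g(\mu,X)\,dX$. The integral equals
\[
 h^{\dim F}\int_F\hat g(h\mu,\mu)\,d\mu .
\]
On each of the finitely many cones of Lemma \ref{LemOrthant}, $\hat g$ is smooth
in its first variable up to the boundary. All its derivatives in that variable
decrease rapidly in the second variable, uniformly in the first. Now apply
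Taylor's formula in $h$ on each cone.
\end{proof}

\begin{theorem}\label{ThmWitten}
Let $M$ be any Hamiltonian $G$-manifold, not necessarily compact, and let
$a\in C_c^\infty(M\times\fg)$. As $h\to0^+$, the Witten integral has an expansion
\[
 \int_\fg\int_Me^{i\langle J(x),X\rangle/h}\,a(x,X)\,\omega^n\,dX
 \;\sim\;\sum_{j\ge0}c_j(a)\,h^j .
\]
\end{theorem}
\begin{proof}
By Weyl's integration formula, the integral is a constant multiple of the
corresponding integral for $T$ with amplitude
$\prod_{\alpha>0}\alpha(X)^2\int_Ga(gx,\Ad_gX)\,dg$. The part away from
$J_T^{-1}(0)$ is $O(h^\infty)$, by integration by parts in $X$. For the remaining
part use \ref{TopModel} and Lemma \ref{LemOsc}.
\end{proof}

\begin{theorem}\label{ThmSpec}
Let $G$ act isometrically on a closed connected riemannian manifold $Q$ of
dimension $m$, with $q=\dim Q/G\ge1$. Let $\Delta_\pi$ be the restriction of the
nonnegative Laplacian $\Delta$ to a nonzero isotypic component $L^2(Q)_\pi$.
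\begin{enumerate}
\item[(1)] As $t\to0^+$, one has
 $\tr e^{-t\Delta_\pi}\sim\sum_{j\ge0}a_j\,t^{(j-m)/2}$, without logarithmic terms.
\item[(2)] The number of eigenvalues of $\Delta_\pi$ not exceeding $\Lambda^2$ is
 $N_\pi(\Lambda)=c\,\Lambda^q+O(\Lambda^{q-1})$, with $c>0$.
\end{enumerate}
\end{theorem}
\begin{proof}
By Weyl's integration formula, an invariant operator with smooth kernel $k$ has
trace $\int_T\int_Qw(g)\,k(gx,x)$ on $L^2(Q)_\pi$, for a fixed smooth function
$w$. In both parts only pairs $(g,x)$ near the compact set $\{gx=x\}$ will
contribute. So we may work near a pair $(g_0,x_0)$ with $g_0x_0=x_0$.

Let $S\subset T$ be the stabilizer of $x_0$, write $\ft=\mathfrak s\oplus\fm$, and
split the slice as $V_0\oplus V_1$, where $V_0$ is the fixed space of $g_0$. In
tube coordinates $x=(y,v_0,v_1)\in\fm\times V_0\times V_1$, an element
$g=g_0\exp(X+X')$ with small $X\in\mathfrak s$ and $X'\in\fm$ satisfies
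\[
 gx-x=\big(X',\,(e^X-1)v_0,\,(g_0e^X-1)v_1\big)=A(X)\,\delta,\qquad
 \delta=(X',Xv_0,v_1).
\]
The matrix $A(X)$ is smooth and invertible. Put $\zeta=(X',X,v_1)$. For a
covector $\xi=(\xi_\fm,\xi_0,\xi_1)$ we have
$\langle\delta,\xi\rangle=\langle\zeta,\Psi\rangle$, where $\Psi=\Psi(v_0,\xi)$ is
linear in $\xi$. The term $\langle Xv_0,\xi_0\rangle$ is the moment map of a
unitary torus action on $V_0\otimes\C$. Hence $\Psi$ is a model map in the
variables $(y,v_0,\xi)$, and $\zeta$ is the variable in $\mathfrak a$.

(1) Put $h=\sqrt t$. By the Minakshisundaram--Pleijel expansion, it suffices to
expand $\int e^{-d(gx,x)^2/4h^2}u(g,x)$ in powers of $h$, for smooth $u$ supported
in our chart. We have $d(gx,x)^2=\langle\Gamma\delta,\delta\rangle$ with a smooth
positive definite matrix $\Gamma=\Gamma(g,x)$. Therefore
\[
 e^{-d(gx,x)^2/4h^2}=\pi^{-m/2}(\det\Gamma)^{-1/2}
 \int e^{i\langle\zeta,\Psi\rangle/h}\,e^{-\langle\Gamma^{-1}\xi,\xi\rangle}\,d\xi,
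\]
and Lemma \ref{LemOsc} applies.

(2) Choose a positive even Schwartz function $\psi$ of integral one whose Fourier
transform is supported in a small interval around $0$. Then
$(\psi*dN_\pi)(\Lambda)$ is the trace of
$\frac1{2\pi}\int\hat\psi(s)\,e^{is(\Lambda-\sqrt\Delta)}\,ds$ on $L^2(Q)_\pi$.
Outside our charts, the wave kernel at $(gx,x)$ is smooth for small $s$. Inside a
chart we use H\"ormander's parametrix \cite{Hor}. Up to a smooth term, it writes
the kernel as an oscillatory integral with a classical amplitude and phase
$\varphi-s|\xi|_x$. Here $\varphi$ is homogeneous of degree one in $\xi$ and
equals $\langle gx-x,\xi\rangle+O(|gx-x|^2|\xi|)$. A homogeneous change of $\xi$,
depending on $(g,x)$, turns $\varphi$ into $\langle\zeta,\Psi\rangle$ and $|\xi|_x$
into a positive homogeneous function $p(\zeta,y,v_0,\xi)$.

After rescaling $\xi$ by $\Lambda$, the total phase is $\Lambda$ times
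$\langle\zeta,\Psi\rangle+s(1-p)$. Integration by parts in $s$ shows that only a
neighborhood of $p=1$ contributes. For $|\xi'|=1$ and $\tau$ near $1$, put
\[
 \xi=\tau\xi'/p(\zeta,y,v_0,\xi'),\qquad
 \zeta'=\tau\zeta/p(\zeta,y,v_0,\xi').
\]
For small $\zeta$ this is a change of variables, and the phase becomes
$\langle\zeta',\Psi(v_0,\xi')\rangle+s(1-\tau)$. Stationary phase in $(s,\tau)$
leaves a series in integer powers of $\Lambda$. Its coefficients are integrals
over $|\xi'|=1$ with phase $\Lambda\langle\zeta',\Psi(v_0,\xi')\rangle$. Insert into
each of them a bump function of $\tau>0$ with integral one, and substitute
$\xi=\tau\xi'$, $\zeta=\zeta'/\tau$. The result is an integral as in Lemma
\ref{LemOsc}. Thus $\psi*dN_\pi$ has an expansion in integer powers of $\Lambda$.

It is known that $N_\pi(\Lambda)\sim c\Lambda^q$ with $c>0$ \cite{Don,BH79}. So the
expansion starts with $qc\Lambda^{q-1}$, and the Tauberian argument of \cite{Hor}
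gives $N_\pi=\psi*N_\pi+O(\Lambda^{q-1})$. For $q\ge2$ the claim follows by
integration. For $q=1$ we obtain $N_\pi=c\Lambda+c'\log\Lambda+O(1)$. If $c'$ were
not zero, the heat trace would contain a term $\log t$, contrary to (1).
\end{proof}

\section{Traces on the reduced algebra}\label{SecTrace}

\begin{topic}{\bf Coefficients }
To treat vector bundles we allow coefficients in a finite dimensional
representation $U$ of $G$. The algebra $\cA_U=\cA\otimes\End U$ carries the
diagonal $G$-action and the trace $\Tr\otimes\tr$. The map
$\xi\mapsto\qJ(\xi)\otimes1+i\lambda\,(1\otimes\xi_U)$ is equivariant and satisfies
(\ref{EqQMM}). We denote this trace and this map by $\Tr$ and $\qJ$ again, and put
$\cI_U=(\cA_U\star\qJ(\fg))^G$.
\end{topic}

\begin{topic}{\bf Spectral distributions }
Let $\xi_1,\dots,\xi_r$ be an orthonormal basis of $\ft$, and let $\mu_j$ be the
corresponding coordinates on $\ft^*$. The elements $\qJ(\xi_j)$ commute. For
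$\phi\in C^\infty(\ft^*)$ define
\begin{equation}\label{EqCalc}
 \phi(\qJ)(x)=\sum_{\gamma\in\mathbb N^r}
 \frac{(\partial^\gamma\phi)(J_T(x))}{\gamma!}\;
 \big(\qJ-J_T(x)\big)^{\star\gamma}(x).
\end{equation}
The sum is finite at each order in $\lambda$. Indeed, in the coefficient of
$\lambda^k$ of the star power, only a bounded number of the $|\gamma|$ factors are
differentiated or replaced by a term of higher order, and the other factors
vanish at $x$.

For a polynomial $\phi$, formula (\ref{EqCalc}) is ordinary substitution. At each
point and each order in $\lambda$, the two identities below involve only finite
jets of the functions. They hold for polynomials by (\ref{EqQMM}), and so they
hold in general:
\[
 (\phi\psi)(\qJ)=\phi(\qJ)\star\psi(\qJ),\qquad
 \phi(\qJ)\star u=u\star(S_\beta\phi)(\qJ)\quad\text{if $u$ has weight $-\beta$}.
\]
Here $S_\beta=\exp(\lambda\partial_\beta)$ is the formal shift by $\lambda\beta$.
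The {\it spectral distribution} of $a\in\cA_U$ is
\[
 \nu_a(\phi)=\Tr\big(a\star\phi(\qJ)\big).
\]
\end{topic}

\begin{lemma}\label{LemNu}
\begin{enumerate}
\item[(1)] $\lambda^n\nu_a$ is a power series in $\lambda$ with admissible
 coefficients. Its constant term is $(J_T)_*(\tr a_0\;e^{\omega/2\pi})$, where $a_0$
 is the leading term of $a$.
\item[(2)] $\nu_{a\star\qJ(\xi_j)}=\mu_j\,\nu_a$.
\item[(3)] If $u$ has weight $-\beta$, then $\nu_{v\star u}=S_\beta\,\nu_{u\star v}$ for
 all $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (\ref{EqCalc}), each coefficient of $\lambda^n\nu_a(\phi)$ is a finite sum of
integrals of functions $(\partial^\gamma\phi)\circ J_T$ against smooth densities.
This gives (1). Statement (2) is the first identity above. For (3), the second
identity gives
\[
 \nu_{u\star v}(\phi)=\Tr\big(v\star\phi(\qJ)\star u\big)
 =\nu_{v\star u}(S_\beta\phi)=(S_{-\beta}\,\nu_{v\star u})(\phi).\qedhere
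\]
\end{proof}

Put $D=\prod_{\alpha\in R}(1-S_\alpha)$. For a chamber $\fc$ and $a\in\cA_U^G$ we
now define
\begin{equation}\label{EqTr}
 \Tr_\fc(a)=\frac{\lambda^r}{|W|}\;\ev_\fc(D\nu_a).
\end{equation}
The limit exists coefficientwise by Proposition \ref{PropChamber}. As $D$ is
divisible by $\lambda^{|R|}$, the value lies in $\lambda^{-d}\C[[\lambda]]$, where
$d=n-\dim G$.

\begin{theorem}\label{ThmTrace}
The functional $\Tr_\fc$ vanishes on commutators in $\cA_U^G$ and on $\cI_U$. In
particular it is a trace on $\cA_0$. Moreover, $\Tr_\fc(a)$ depends only on the
germ of $a$ along $Z$.
\end{theorem}
\begin{proof}
Commutators are annihilated by Lemma \ref{LemNu} (3) with $\beta=0$.

Let $a\in\cI_U$. Extend the inner product bilinearly to $\fg_\C$, and choose root
vectors with $(E_\alpha,E_{-\alpha})=1$. Then
$[E_\alpha,E_{-\alpha}]=i\sum_j\alpha_j\xi_j$, where $\alpha_j=\alpha(\xi_j)$. By
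averaging over $G$ we find an equivariant linear map $b:\fg_\C\to\cA_U$ with
\[
 a=\sum_jb(\xi_j)\star\qJ(\xi_j)+\sum_{\alpha\in R}a_\alpha,\qquad
 a_\alpha=b(E_{-\alpha})\star\qJ(E_\alpha).
\]
Put $B_j=\nu_{b(\xi_j)}$ and $B_\alpha=\sum_j\alpha_jB_j$. By (\ref{EqQMM}) and the
equivariance of $b$,
\[
 [\qJ(E_\alpha),b(E_{-\alpha})]_\star=-\lambda\sum_j\alpha_j\,b(\xi_j).
\]
Lemma \ref{LemNu} (3) therefore gives $(1-S_\alpha)\nu_{a_\alpha}=\lambda B_\alpha$.

Let $D_\alpha=\prod_{\beta\neq\alpha}(1-S_\beta)$. Since
$S_\alpha\mu_j=(\mu_j+\lambda\alpha_j)S_\alpha$, we have
$D\mu_j=\mu_jD-\lambda\sum_\alpha\alpha_jS_\alpha D_\alpha$. With Lemma \ref{LemNu}
(2) it follows that
\begin{align*}
 D\nu_a&=\sum_jD(\mu_jB_j)+\lambda\sum_\alpha D_\alpha B_\alpha\\
 &=\sum_j\mu_j\,DB_j+\lambda\sum_\alpha(1-S_\alpha)D_\alpha B_\alpha
 =\sum_j\mu_j\,DB_j+\lambda D\sum_\alpha B_\alpha .
\end{align*}
The last sum is zero because the roots add up to zero. The coefficients of $DB_j$
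are admissible, hence bounded near $0$ in $\fc$. Thus $\ev_\fc(D\nu_a)=0$.

Finally, let $\Omega$ be the sum of the star squares of $\qJ$ over an orthonormal
basis of $\fg$. It is invariant and has leading term $|J|^2$, so it is invertible
on $M\setminus Z$. If $a$ vanishes near $Z$, then
$a=(a\star\Omega^{-1})\star\Omega$ lies in $\cI_U$.
\end{proof}

The next result shows that $\Tr_\fc$ deforms the classical integral.

\begin{proposition}\label{PropLead}
Assume that some point of $Z$ has finite stabilizer, and let
$(M_0^\circ,\omega_0)$ be the orbifold of orbits of such points. Then $M_0^\circ$
has finite volume, and for every chamber $\fc$ and all $a\in\cA^G$,
\[
 \Tr_\fc(a)=(2\pi\lambda)^{-d}
 \Big(\int_{M_0^\circ}a_0\,\frac{\omega_0^d}{d!}+O(\lambda)\Big).
\]
\end{proposition}
\begin{proof}
Let $Z'\subset Z$ be the closed set of points with infinite stabilizer. Let
$\beta_t$ be $t^{-\dim G}$ times the Liouville measure of $M$ restricted to
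$\{|J|\le t\}$. We first prove the following statement.
\begin{itemize}
\item[($*$)] The measures $\beta_t$, $t>0$, are uniformly bounded on compact sets,
 and every weak limit as $t\to0$ gives mass zero to $Z'$.
\end{itemize}
We do so for all compact groups and all Hamiltonian manifolds in which
$Z\setminus Z'$ is dense in $Z$, by induction on the dimension of the manifold.
The statement is local, and it is clear outside $Z'$, because $J$ is a submersion
along $Z\setminus Z'$. Near a point of $Z'$ use (H1) and write $V=V^H\oplus V'$.
Since $|J|^2=|y|^2+|J_{V'}|^2$, it suffices to treat the action of $H$ on $V'$.

By induction we are left with a linear action on $V$ with $V^G=0$ and
$\dim G>0$. At a nonzero point of $Z$ the space $V'$ has smaller dimension, so
($*$) holds away from the origin. For $A=\{1/2\le|v|\le1\}$, homogeneity gives
\[
 \beta_t(sA)=s^{2d}\beta_{t/s^2}(A)\le Cs^{2d},\qquad 2d=\dim V-2\dim G .
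\]
Here $d>0$. Indeed, $Z\setminus Z'$ is a nonempty manifold of dimension
$\dim V-\dim G$, and with each point it contains its orbit and its ray, which
together have dimension $\dim G+1$. Summing over dyadic shells, the ball of radius
$s$ has $\beta_t$-measure $O(s^{2d})$, uniformly in $t$. This proves ($*$).

Choose the positive roots so that $\fc$ lies in the positive Weyl chamber. Put
$f=a_0$ and $I(f)=\int_{M_0^\circ}fe^{\omega_0/2\pi}$. If $f$ vanishes near $Z'$,
then the reduced spaces near $0$ fiber over $M_0^\circ$ on the support of $f$,
with coadjoint orbits as fibers. Hence
$m_f(\mu)=\varpi(\mu)\big(I(f)+O(|\mu|)\big)$. For $\phi$ as in (\ref{EqMf}) this
gives
\[
 t^{-|R|/2}\int m_f(t\mu)\,\varpi\,\phi\;d\mu
 =t^{-\dim G}\int_Mf\,\phi(J/t)\,e^{\omega/2\pi}
 \longrightarrow I(f)\int\varpi^2\phi\;d\mu
\]
as $t\to0$. By ($*$), the volume of $M_0^\circ$ is finite and this limit formula
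holds for all invariant $f$.

By (\ref{EqHC}) and Proposition \ref{PropChamber}, $m_f$ is smooth on $\fc$ up to
the vertex. Taking $\phi$ with support in $G\cdot\fc$, we see that its Taylor
series there has no terms of degree less than $|R|/2$, and that its term of degree
$|R|/2$ is $I(f)\,\varpi$. The lowest term of $D$ is
$\lambda^{|R|}\prod_{\alpha>0}\partial_\alpha\prod_{\alpha>0}(-\partial_\alpha)$. So
the coefficient of $\lambda^{-d}$ in $\Tr_\fc(a)$ is
$|W|^{-1}I(f)\prod_{\alpha>0}\partial_\alpha\varpi$. By Weyl's denominator formula,
$\prod_{\alpha>0}\partial_\alpha\varpi=\sum_{w\in W}\det(w)\,\varpi(w\rho)=|W|$.
\end{proof}

\section{The index theorem}\label{SecIndex}

\begin{topic}\label{TopIdem}{\bf Idempotents }
Let $a\in\cA_U$ be invariant and put $x=a\star a-a$. Wherever the leading term of
$x$ has spectrum in the disc $|z|<1/4$, the formula
\begin{equation}\label{EqIdem}
 e=\tfrac12+\big(a-\tfrac12\big)\star(1+4x)^{-1/2}
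\end{equation}
defines an invariant idempotent. The root is defined by the Cauchy integral of
the star resolvent. Thus every equivariant vector bundle $E$ over a compact
invariant set is the image of the leading term of an invariant idempotent, for a
suitable $U$. If two invariant idempotents $e,e'$ have equivariantly isomorphic
bundles, then $e=u\star v$ and $e'=v\star u$ for invariant $u,v$ with coefficients
in $U\oplus U'$. The usual proof \cite[Chap.~6]{Fed96} preserves invariance.

Let $Y$ be as in (H2), and let $\chi$ be an invariant cutoff function which is
supported in the interior of $Y$ and equals $1$ near $Z$. By Theorem
\ref{ThmTrace}, the formula $\ind_\fc(E)=\Tr_\fc(\chi e)$ defines a homomorphism
\[
 \ind_\fc:K_G(Y)\longrightarrow\lambda^{-d}\,\C[[\lambda]] .
\]
\end{topic}

We first compute the spectral distribution of an idempotent which is defined on
all of $M$.

\begin{proposition}\label{PropEquiv}
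Let $e\in\cA_U$ be a $T$-invariant idempotent with bundle $E$. Then
\[
 \nu_e=\DHm\big(M,\ \ch_T(E)\,\hat A_T(M)\,e^{\theta'}\big).
\]
\end{proposition}
\begin{proof}
{\it Step 1.} Both sides are defined for every Hamiltonian $T$-manifold with
proper moment map. In this generality we show that they agree at each value $\mu$
for which $T$ acts freely on $J_T^{-1}(\mu)$.

Near the level set, $E$ is pulled back from the quotient by $T$. By \ref{TopIdem}
and Lemma \ref{LemNu} (3), we may therefore assume that $T$ acts trivially on $U$.
Let $\Tr_\mu$ be the canonical trace of the star product on $P_\mu$ obtained from
(Q2) with the moment map $\qJ-\mu$. For invariant $a\in\cA$, let $\bar a$ be its
class in the reduced algebra. We claim that
\begin{equation}\label{EqRedTr}
 \lambda^r\nu_a(\mu)=\Tr_\mu(\bar a).
\end{equation}
By a partition of unity we may assume that $a$ is supported in a tube of the form
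$B'\times T\times B''\subset\R^{2n-2r}\times T^*T$, where $B'$ and $B''$ are balls.
The second equivariant cohomology of the tube vanishes. By (Q1), the pair
$(\star,\qJ)$ is equivalent there to the Moyal--Weyl product together with the
momentum coordinate of $T^*T$. The equivalence preserves the functional calculus
and induces an equivalence of the reduced products. So it preserves both sides of
(\ref{EqRedTr}). For the Moyal--Weyl product, both sides equal
$(2\pi\lambda)^{r-n}\int_{B'}a(\cdot,\mu)$. This proves (\ref{EqRedTr}).

Now apply (\ref{EqAIT}) to $\bar e$. By (Q1) and (Q2), the class of the reduced
product is $[\omega_\mu]/2\pi\lambda+\kappa(\theta')$. Moreover
$\hat A(P_\mu)=\kappa(\hat A_T(M))$. Comparison with (D1) completes Step 1.

{\it Step 2.} Let $\delta$ be the difference of the two sides for the compact
manifold $M$. Its coefficients have compact support. Identify $T$ with $(S^1)^r$
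and, for $k\in\mathbb N^r$, put $V_k=\C^{k_1+1}\times\dots\times\C^{k_r+1}$. Let the
$j$-th circle act by scalars on the $j$-th factor, so that the moment map has the
positive orthant as image. Give $V_k$ the Moyal--Weyl product.

The action is free over the open orthant, and the quotients are products of
projective spaces. By Step 1, the two sides of the proposition for $V_k$ and the
idempotent $1$ agree there. They are given by a polynomial
\[
 q_k(\mu)=\lambda^{-r-|k|}\big(\mu^k/k!+O(\lambda)\big).
\]
Now consider $e\otimes1$ on $M\times V_k$. The spectral distribution for
$T\times T$ is $\nu_e\otimes\nu_1$, so that for the diagonal torus it is
$\nu_e*\nu_1$. The other side is a convolution as well, by (D2). If all
coordinates of $\mu$ are large, $T$ acts freely on the level $\mu$ of
$M\times V_k$. Step 1 then gives $(\delta*q_k)(\mu)=0$. Being a polynomial in $\mu$
at each order, $\delta*q_k$ vanishes identically.

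If $\delta$ were not zero, its lowest nonzero coefficient $\delta_0$ would satisfy
$\delta_0*\mu^k=0$ for all $k$. But a compactly supported distribution whose
moments all vanish is zero. Hence $\delta=0$.
\end{proof}

\begin{topic}\label{TopShift}{\bf The shifted quotient }
Fix a chamber $\fc$ and a small $\epsilon\in\fc$. The stabilizer of $\epsilon$ in
$G$ is $T$, and we put $M_\epsilon=J^{-1}(\epsilon)/T\subset P_\epsilon$. This set
is the zero locus of the section, defined by the $\ft^\perp$-component of $J$, of
the bundle over $P_\epsilon$ associated to $\ft^\perp$. The section is
transversal. Indeed, at a point of $J^{-1}(\epsilon)$ the orbit directions
$\xi\in\ft^\perp$ are tangent to $J_T^{-1}(\epsilon)$, and
$\xi\mapsto\operatorname{ad}^*_\xi\epsilon$ maps them bijectively onto $\ft^\perp$.

These directions span the symplectic normal bundle of the orbifold $M_\epsilon$ in
$P_\epsilon$. It is a sum of complex line bundles indexed by the positive roots.
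We write $-c_\alpha$ for their Chern classes. Thus $c_\alpha=\pm\ell(\alpha)$, and
$M_\epsilon$ is Poincar\'e dual to $\prod_{\alpha>0}(-c_\alpha)$.

Since $J^{-1}(\epsilon)\subset Y$, an equivariant bundle $E$ on $Y$ gives an
orbibundle $E_\epsilon$ on $M_\epsilon$, and $\theta_G$ gives a class
$\theta_\epsilon\in H^2(M_\epsilon)((\lambda))$. The retraction induces a map
$\varrho:M_\epsilon\to M_0$. Define
\[
 \mathcal T_\fc=\frac1{|W|}\;e^{\theta_\epsilon}\,\hat A(M_\epsilon)
 \prod_{\alpha>0}\big(e^{c_\alpha/2}-e^{-c_\alpha/2}\big).
\]
\end{topic}

We can now prove the main result.

\begin{theorem}\label{ThmIndex}
Let $G$ be a compact connected Lie group and $M$ a compact connected Hamiltonian
$G$-manifold. Let $(\star,\qJ)$ be an invariant star product with quantum moment
map, and let $\fc$ be a chamber.
\begin{enumerate}
\item[(1)] Every $E\in K_G(Y)$ satisfies
 $\ind_\fc(E)=\int_{M_\epsilon}\ch(E_\epsilon)\,\mathcal T_\fc$.
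\item[(2)] Let $p$ be an idempotent matrix over $\cA_0$, and let
 $\ch(p)\in H^{\mathrm{ev}}(M_0)$ be the Chern character of its symbol. Then
 \[
  \Tr_\fc(p)=\int_{M_\epsilon}\varrho^*\ch(p)\;\mathcal T_\fc .
 \]
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Assume first that $E$ is an equivariant bundle on all of $M$, with idempotent
$e$. By Proposition \ref{PropEquiv}, (D1) and (D3), for small $\mu\in\fc$ we have
\[
 \lambda^r\nu_e(\mu)=\int_{P_\epsilon}\kappa\big(\ch_T(E)\,e^{\theta_T}\big)\,
 \hat A(P_\epsilon)\;e^{\ell(\mu)/\lambda}.
\]
The shift $S_\alpha$ multiplies the integrand by $e^{\ell(\alpha)}$. Hence
\[
 \ind_\fc(E)=\frac1{|W|}\int_{P_\epsilon}\kappa\big(\ch_T(E)\,e^{\theta_T}\big)\,
 \hat A(P_\epsilon)\prod_{\alpha\in R}\big(1-e^{\ell(\alpha)}\big).
\]
Put $s_\alpha=e^{c_\alpha/2}-e^{-c_\alpha/2}$. The last product equals
$\prod_{\alpha>0}(-c_\alpha)\cdot\prod_{\alpha>0}s_\alpha^2/c_\alpha$. Its first
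factor reduces the integral to $M_\epsilon$. There
$\hat A(P_\epsilon)=\hat A(M_\epsilon)\prod_{\alpha>0}c_\alpha/s_\alpha$, and the
formula follows.

For the general case, tensor all $K$-groups with $\C$, and let $I$ be the
augmentation ideal of the representation ring. By {\sc Atiyah--Segal} \cite{AS},
the Chern character identifies the $I$-adic completion of $K_G(Y)$ with
$\prod_kH^{2k}_G(Y)$, and likewise for $M$. By the surjectivity in (H2), $K_G(Y)$
is therefore the sum of $I^kK_G(Y)$ and the image of $K_G(M)$, for every $k$.

Tensoring $E$ with a representation with weights $\beta$ replaces $\nu_{\chi e}$ by
$\sum_\beta S_\beta\,\nu_{\chi e}$. So an element of $I^k$ acts by an operator
divisible by $\lambda^k$, and $\ind_\fc$ maps $I^kK_G(Y)$ into
$\lambda^{k-d}\C[[\lambda]]$. The right side of (1) vanishes on $I^kK_G(Y)$ for
$k>n$. Thus the difference of the two sides is divisible by every power of
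$\lambda$, and so it is zero.

(2) Lift $p$ to a matrix $a$ over $\cA^G$. Then $x=a\star a-a$ has entries in $\cI$,
and its leading term vanishes on $Z$. After shrinking $Y$, formula (\ref{EqIdem})
gives an invariant idempotent $e$ over $Y$. Its bundle $E$ is isomorphic to the
pull-back under $\varrho$ of the symbol of $p$. Moreover $e-a=y\star x$ near $Z$,
for an invariant $y$. Theorem \ref{ThmTrace} gives
$\Tr_\fc(p)=\Tr_\fc(\chi e)=\ind_\fc(E)$, and (1) applies.
\end{proof}

\begin{corollary}
If $0$ is a regular value of $J$, and $\theta_0$ is the image of $\theta_G$ in
$H^2(M_0)((\lambda))$, then
$\Tr_\fc(p)=\int_{M_0}\ch(p)\,\hat A(M_0)\,e^{\theta_0}$ for every chamber $\fc$.
\end{corollary}
\begin{proof}
In this case $\varrho:M_\epsilon\to M_0$ can be taken to be a fibration with fiber
$G/T$. Its vertical tangent bundle has Chern roots $c_\alpha$, and
$\theta_\epsilon=\varrho^*\theta_0$. Thus
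$\mathcal T_\fc=|W|^{-1}\varrho^*\big(\hat A(M_0)e^{\theta_0}\big)\prod_{\alpha>0}c_\alpha$.
The product integrates over the fiber to the Euler characteristic $|W|$.
\end{proof}

\begin{example}
At a singular level the trace does depend on the chamber. Let the circle rotate
both factors of $S^2\times S^2$, each with moment image $[-s,s]$. The quotient at
$0$ is a sphere with two singular points. Each of them is modelled on the cone
$\R^2/\mathbb Z_2$ considered in \cite{Pfl}. Take a Fedosov product for which $J$
itself is a quantum moment map and $\theta'=0$. Then
$\nu_1(\mu)=\lambda^{-2}(2s-|\mu|)$ for small $\mu\neq0$. Replacing $J$ by
$\qJ=J-\lambda\tau$ with $\tau\in\C$, we obtain for the two chambers
\[
 \Tr_\pm(1)=\frac{2s}{\lambda}\mp\tau .
\]
If $a$ vanishes near the two singular points, then $\nu_a$ is smooth at $0$. So for
$\tau\neq0$, the difference $\Tr_+-\Tr_-$ is a nonzero trace supported at these
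two points.
\end{example}

Combining Theorem \ref{ThmTrace}, Proposition \ref{PropLead} and Theorem
\ref{ThmIndex}, we arrive at the following statement.

\begin{corollary}
Assume that the action is locally free at some point of $J^{-1}(0)$. Then every
star product on $M_0$ obtained by quantum reduction has a trace which deforms the
Liouville integral. Its value on an idempotent is the pairing of the Chern
character with the homology class
$\varrho_*\big(\mathcal T_\fc\cap[M_\epsilon]\big)\in H_{\mathrm{ev}}(M_0)((\lambda))$.
\end{corollary}

\end{document}
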